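# A Gutzwiller trace formula for black holes and the number of quasinormal modes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Strohmaier–Zelditch trace formula to real-analytic stationary spacetimes with horizons and ergoregions. The only dynamical hypothesis is that null geodesics of zero energy are past incomplete. In $d$ space dimensions we show that there are $O(R^d)$ quasinormal frequencies of modulus at most $R$. The sum $\sum e^{-i\omega t}$ over all of them equals the geometric wave trace for $t>0$, and we compute its leading singularities at periodic null geodesics and as $t\to0^+$. The results apply to every subextremal Kerr–de Sitter black hole, where the counting function is shown to lie between two positive multiples of $R^3$.

## 1. Introduction

### 1.1 Previous results

Strohmaier and Zelditch [SZ] proved a Gutzwiller–Duistermaat–Guillemin trace formula and a Weyl law for spatially compact spacetimes with an everywhere timelike Killing field. They proposed extending the formula to vacuum black holes. There the Killing field becomes spacelike, waves leave through horizons, and eigenvalues are replaced by complex quasinormal frequencies. Even to define the spectral side of a trace formula, one must count these frequencies in the whole complex plane.

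The best previous results are the following.

- **Discreteness.** The Kerr–de Sitter frequencies form a discrete set. This is due to Dyatlov [D1], Vasy [V] and, in the full subextremal range, Petersen–Vasy [PV1, PV2].
- **Strips.** Their distribution in strips $\operatorname{Im}\omega>-C$ was described by Sá Barreto–Zworski [SBZ] without rotation and by Dyatlov [D2] for slow rotation.
- **Discs and sectors.** Jézéquel [J1] proved the bound $O(R^3)$ for Schwarzschild–de Sitter, and left even the slowly rotating case open. Hitrik–Zworski [HZ] proved the matching lower bound. Asymptotics in a thin sector are known for nonrotating black holes [HZ, St]. A Weyl law of order $R^d$ for general black holes is conjectured in [Ja].
- **Trace formulas.** Oltman–Pineau [OP] proved a Poisson formula for each spherical harmonic on Schwarzschild–de Sitter. Their global trace is defined by summing these formulas after subtracting counterterms.

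To my knowledge, neither a polynomial bound in discs nor a trace formula was known for any rotating Kerr–de Sitter metric.

### 1.2 Results

Let $X$ be a compact connected real-analytic manifold of dimension $d\ge2$, possibly with boundary, and let $X^\circ$ be its interior. On $M=\mathbb R\times X$ consider

$$g=-N^2dt^2+h_{ij}(dx^i+\beta^idt)(dx^j+\beta^jdt),\qquad P=-\nabla^\mu\nabla_\mu+W .$$

The function $N>0$, the vector field $\beta$, the Riemannian metric $h$ and the real potential $W$ are analytic and independent of $t$. Put

$$Z=\partial_t,\qquad V=-g(Z,Z),\qquad \nu=N^{-1}(\partial_t-\beta),\qquad dS=d\mathrm{vol}_h .$$

The normal $\nu$ is future-directed. We do not assume that $Z$ is timelike. Our hypotheses are:

**(O) Outflow.** Future-directed causal vectors at $\partial M$ point strictly out of $M$.

**(R) Redshift.** Every null geodesic orthogonal to $Z$ is past incomplete.

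For a black hole, (O) says that the boundary lies behind the horizons. On a horizon generator, (R) is positivity of the surface gravity. Both conditions are vacuous in the setting of [SZ].

As in [V, PV1], quasinormal modes are solutions that are smooth across the horizons:

$$\mathcal Q_\omega=\{u\in C^\infty(M):\ Pu=0,\ (Z+i\omega)^ku=0\text{ for some }k\}.$$

Sums over $\omega$ are taken with multiplicity $\dim\mathcal Q_\omega$. Let $\mathcal N(R)$ be the number of frequencies with $|\omega|\le R$, counted in this way.

Let $G(p,p')$ be the retarded Green function of $P$. We define the wave trace by the same expression as in [SZ]:

$$\Theta(t)=\int_X\big[(\nu_p-\nu_{p'})G\big]\big((t,x),(0,x)\big)\,dS(x),\qquad t>0. \tag{1}$$

Let $\Phi^t$ be the Hamiltonian flow on $T^*X\setminus0$ of the energy $H=N|\xi|_h-\beta\cdot\xi$. It describes future-directed null geodesics parametrized by $t$. We call $T>0$ a *period* if $\Phi^T$ has a fixed point. By Lemma 1 below, $H\ne0$ at such points.

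Finally, let $\chi_+^a(s)=s_+^a/\Gamma(a+1)$, continued analytically in $a$. Thus $\chi_+^{-k}=\delta^{(k-1)}$ for positive integers $k$.

**Theorem 1.** *Assume (O) and (R).*

*(a) $\mathcal N(R)\le CR^d$ for $R\ge1$, and $\operatorname{Im}\omega$ is bounded above.*

*(b) Formula (1) defines a distribution on $(0,\infty)$, and*

$$\sum_\omega e^{-i\omega t}=\Theta(t)\quad\text{in }\mathcal D'((0,\infty)).$$

*(c) $\Theta$ is smooth away from the periods. Suppose the fixed set of $\Phi^T$ in $\{|H|=1\}$ consists of finitely many orbits $\gamma$, with primitive periods $T^\#_\gamma$ and linear Poincaré maps $P_\gamma$ satisfying $\det(I-P_\gamma)\ne0$. Then near $T$, modulo $L^1_{\rm loc}$,*

$$\Theta(t)=2\operatorname{Re}\sum_\gamma\frac{i^{-m_\gamma}\,T_\gamma^\#}{2\pi i\,|\det(I-P_\gamma)|^{1/2}}\,(t-T-i0)^{-1}.$$

*Here $m_\gamma$ is the Maslov index of $\gamma$ as an orbit of $|H|$.*

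*(d) Zero is a regular value of $V$. For small $t>0$, $\Theta$ is smooth and*

$$\Theta(t)=\mathcal A\,t^{-d}+O(t^{1-d}),\qquad \mathcal A=2\pi^{\frac{1-d}2}\int_X\chi_+^{-\frac{d+1}2}(V)\,N\,dS .$$

*Moreover,*

$$\sum_{1\le|\omega|\le R}(i\omega)^{-d}=\frac{\mathcal A}{(d-1)!}\log R+O(1). \tag{2}$$

*If $\mathcal A\ne0$, then $\mathcal N(R)\ge cR^d$ for some $c>0$ and all large $R$.*

The coefficient $\mathcal A$ is a regularization of the Weyl volume $\int NV^{-(d+1)/2}dS$ of [SZ]. For $d=3$ it equals $\frac2\pi\int\delta'(V)N\,dS$, an integral over the ergosurface $\{V=0\}$. For example, de Sitter space has $V=1-r^2$ and $\mathcal A=2$. This agrees with the known conformally coupled mode sum $(e^{-t}+e^{-2t})(1-e^{-t})^{-3}$.

**Theorem 2.** *Consider any subextremal Kerr–de Sitter spacetime, with $W$ a real constant. Let $Z=\partial_t+\Omega\partial_\phi$ be timelike at some point of the equatorial plane between the event and cosmological horizons. Then (O) and (R) hold, so Theorem 1 applies. Furthermore, there are $c,C>0$ with*

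$$cR^3\le\mathcal N(R)\le CR^3\qquad\text{for all large }R.$$

The allowed $\Omega$ form a nonempty open interval, bounded by the angular velocities of the two equatorial light rings. It contains the choices made in [PV1, PV2]. It contains $\Omega=0$ whenever the two ergoregions of $\partial_t$ have disjoint closures.

Conditions (O) and (R) are open. Hence Theorem 1 also holds for $C^2$-small analytic stationary perturbations of Kerr–de Sitter, with no further symmetry.

We do not prove that $\mathcal N(R)/R^3$ converges, and we do not treat asymptotically flat ends. We also require analyticity throughout $X$, whereas [J1] requires it only near the horizons.

### 1.3 Method

Averaging the propagator in time removes all singularities except those of zero energy. By (R), the flow strictly lowers the frequency of the remaining ones. The averaged propagator is therefore strictly triangular with respect to frequency shells, up to an error controlled by its analytic wave front set. Two choices of cutoffs in this one matrix give (a) and (b).

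The use of triangular frequency decompositions to obtain trace class operators comes from hyperbolic dynamics: see Baladi–Tsujii [BT] and Jézéquel [J2, J3]. The link between redshift and high regularity underlies [V, W]. The derivation of a lower bound from the behaviour at $t=0$ follows Guillopé–Zworski [GZ].

## 2. Null geodesics and the propagator

A future-directed null geodesic has momentum $-H\,dt+\xi$, where $z=(x,\xi)$ follows $\Phi^t$. Its affine parameter satisfies $ds=N\,dt/|z|$, where $|z|=|\xi|_h$. We write $-z=(x,-\xi)$.

Let $\rho$ be a boundary defining function. By (O) there are $c_0,\rho_0>0$ such that $d\rho/dt\le-c_0$ along future-directed causal curves in $\{\rho\le\rho_0\}$. Thus past-directed causal curves stay in $M$, and $\Phi^{-t}$ is defined for all $t\ge0$. Moreover,

$$(0,y)\text{ is in the causal past of }(t,x)\ \Longrightarrow\ \rho(y)\ge\min(\rho(x)+c_0t,\rho_0). \tag{3}$$

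If $\partial X=\emptyset$, take $\rho=\rho_0=c_0=1$, so that (3) still holds.

Extend the coefficients smoothly to a closed manifold $\tilde X\supset X$. The resulting spacetime is globally hyperbolic. Let $\tilde U(t)$ be its evolution of Cauchy data $(u,\nu u)$. By (3), this induces a semigroup $U(t)$ on $\mathcal E=H^1(X)\oplus L^2(X)$, independent of the extension, with $\|U(t)\|\le Ce^{Ct}$.

The semigroup preserves $\mathcal E^\infty=C^\infty(X)^2$. There it commutes with its generator $\mathcal G$, a matrix of differential operators. Cauchy data identify $\mathcal Q_\omega$ with the generalized eigenspace of $\mathcal G$ in $\mathcal E^\infty$ for the eigenvalue $-i\omega$. In particular $\operatorname{Im}\omega\le C$.

By Green's formula, for $t>0$ the kernel of $U(t)$ with respect to $dS$ is

$$U(t,x,y)=\begin{pmatrix}-\nu_{p'}G&G\\-\nu_p\nu_{p'}G&\nu_pG\end{pmatrix}\big((t,x),(0,y)\big).$$

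So (1) is the flat trace $\int_X\operatorname{tr}U(t,x,x)\,dS$.

Let $\Sigma=\{H=0\}\subset T^*X\setminus0$.

**Lemma 1.** *There is a continuous positive function $q$ on $T^*X\setminus0$, homogeneous of degree one, such that*

$$q(-z)=q(z),\qquad q(\Phi^{-t}z)>q(z)\qquad(z\in\Sigma,\ t>0).$$

*Proof.* For $z\in\Sigma$, let $1/q(z)$ be the affine length of the geodesic to the past:

$$\frac1{q(z)}=\int_0^\infty\frac{N(\Phi^{-t}z)}{|\Phi^{-t}z|}\,dt .$$

It is finite by (R). Homogeneity and strict monotonicity are immediate.

Finiteness implies that $|\Phi^{-t}z|$ is unbounded. By compactness of $\Sigma\cap\{|z|=1\}$, there is $T_0$ such that

$$\text{for each }z\in\Sigma\text{ there is }t\in[1,T_0]\text{ with }|\Phi^{-t}z|>2|z|. \tag{4}$$

Iteration gives $|\Phi^{-t}z|\ge c\,2^{t/T_0}|z|$. Hence $q$ is continuous on $\Sigma$.

The sets $\Sigma$ and $-\Sigma$ are disjoint, because $H(z)+H(-z)>0$. Extend $q$ evenly to $-\Sigma$, and then to all of $T^*X\setminus0$ by Tietze's theorem on the cosphere bundle. ∎

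The proof shows that (R) is equivalent to (4). This gives the openness asserted in §1.2.

We write $WF_A$ for the analytic wave front set and use the following standard theorem ([Hö1, Theorem 8.6.1], [Hö2], [Sj]). Let $Q$ have analytic coefficients and real principal symbol $p$. Then $WF_A(u)\setminus WF_A(Qu)\subset\{p=0\}$. Any bicharacteristic segment that avoids $WF_A(Qu)$, and on which $\partial_\xi p\neq0$, is either contained in or disjoint from $WF_A(u)$.

**Lemma 2.** *Over $(0,\infty)\times X^\circ\times X^\circ$, every point $(t,x,y;\tau,\xi,-\eta)$ of $WF_A(U)$ satisfies, after possibly changing the sign of the whole covector,*

$$\eta\ne0,\qquad (x,\xi)=\Phi^t(y,\eta),\qquad\tau=-H(y,\eta).$$

*Proof.* It suffices to treat $G(t,x,y)=G((t,x),(0,y))$ on $\mathbb R\times X^\circ\times X^\circ$. Let $P$ act in $(t,x)$. Let $P'$ be $P$ acting in $(t,y)$, with $\partial_t$ replaced by $-\partial_t$. Both $PG$ and $P'G$ are delta distributions with analytic wave front set

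$$\mathcal C=\{t=0,\ x=y,\ \xi=\eta\}.$$

Take a point of $WF_A(G)$ with $t>0$. Each of $(\tau,\xi)$ and $(\tau,\eta)$ is null or zero.

Suppose $(\tau,\xi)\neq0$. Follow the bicharacteristic of $P$ towards decreasing $t$, with $(y,\eta)$ fixed. It stays over $X^\circ$ and reaches $t<0$, where $G=0$. It must therefore meet $\mathcal C$, which is the assertion.

Suppose instead that $(\tau,\xi)=0$, so $\eta\ne0$. Follow the bicharacteristic of $P'$ towards decreasing $t$, with $(x,\xi)$ fixed. It never meets $\mathcal C$, so it stays over $\operatorname{supp}G$. But either it reaches $t<0$, or $y$ approaches $\partial X$. In both cases it leaves $\operatorname{supp}G$, in the second case by (3). This is a contradiction. ∎

By Lemma 1, $\Phi^t$ has no fixed point in $\Sigma$ for $t>0$. Lemma 2 therefore shows that $WF(U)$ contains no point $(t,x,x;0,\xi,-\xi)$. So $U$ can be restricted to $x=y$ [Hö1, Theorem 8.2.4]. By (3), the restriction is supported in $\{\rho\ge\rho_0\}$. Hence $\Theta$ is well defined.

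The wave front rules for restriction and integration give

$$WF(\Theta)\subset\{(t,\pm H(z)):\Phi^tz=z\}.$$

This proves the first assertions of (b) and (c).

## 3. An almost triangular matrix

**Cutoffs.** Let $\sigma\in\{1,2\}$. A sequence $\chi^{(n)}$ of smooth functions supported in a fixed compact set $K_0$ is called *$\sigma$-regular* if, for every multi-index $\alpha$,

$$|\partial^{\alpha+\alpha'}\chi^{(n)}|\le C_\alpha(C_\alpha n^\sigma)^{|\alpha'|}\qquad(|\alpha'|\le n).$$

This property is preserved by products and by analytic changes of variables. There are $\sigma$-regular cutoffs equal to one on a given compact set and supported in a given neighbourhood of it. For $\sigma=1$ these are the Ehrenpreis cutoffs [Hö1, Theorem 1.4.2]. For $\sigma=2$ we take a function of Gevrey class 2, independent of $n$.

We use [Hö1, Lemma 8.4.4]. If $F$ is a closed cone and $WF_A(u)\cap(K_0\times F)=\emptyset$, then

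$$|\widehat{\chi^{(n)}u}(\zeta)|\le C\,(Cn^\sigma/|\zeta|)^n\qquad(\zeta\in F,\ n\ge1). \tag{5}$$

**Charts.** Fix $0<t_0<t_1$. Put $\delta=\min(c_0t_0,\rho_0)$ and $K=\{\rho\ge\delta/2\}$. By Lemma 1 and compactness, there is $\lambda>1$ with

$$q(\Phi^{-t}z)\ge\lambda^4q(z)\qquad(z\in\Sigma,\ t\ge t_0).$$

Choose finitely many analytic coordinate balls $O_j''\Subset O_j'\Subset O_j\Subset X^\circ$, with centres $x_j$, such that the $O''_j$ cover $K$ and $\overline{O_j}\subset(-\pi,\pi)^d$ in its chart. Put $q_j(\xi)=q(x_j,\xi)$ and $q_j(0)=0$. Take the balls so small that

$$\lambda^{-1}\le q(x,\xi)/q_j(\xi)\le\lambda\qquad(x\in\overline{O_j},\ \xi\neq0).$$

Let $U_{jj'}(t,x,y)$ be the kernel of $U(t)$ in the charts $j,j'$, with respect to Lebesgue measure. By Lemma 2, any covector $(0,\xi,-\eta)$ in its analytic wave front set over $[t_0,t_1]\times\overline{O_j}\times\overline{O_{j'}}$ satisfies $q_{j'}(\eta)\ge\lambda^2q_j(\xi)>0$. Therefore (5) applies to $U_{jj'}$ on the cone

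$$F_{jj'}=\{(0,\xi,-\eta):\ q_{j'}(\eta)\le\lambda q_j(\xi)\}. \tag{6}$$

Take $\sigma$-regular cutoffs $\psi_j$, supported in $O_j'$ and equal to one on $O_j''$. Take $\sigma$-regular cutoffs $\tilde\chi_j$, supported in $O_j$ and equal to one on $O_j'$. Set $\chi_j=\psi_j\prod_{i<j}(1-\psi_i)$, so that $\sum\chi_j=1$ on $K$. We suppress their dependence on $n$.

**The matrix.** Let $\varphi_n$ be smooth, supported in $[t_0,t_1]$ and bounded in $L^1$, and suppose $e^{-n}\varphi_n$ is $\sigma$-regular. Put

$$L=\int\varphi_n(t)U(t)\,dt .$$

Let $\mathcal H$ be the space of $\mathbb C^2$-valued $\ell^2$ sequences indexed by pairs $(j,\xi)$ with $\xi\in\mathbb Z^d$. With $D_\xi=\operatorname{diag}(\langle\xi\rangle,1)$, define

$$(\mathcal Ff)_{j,\xi}=D_\xi\,\widehat{\chi_jf}(\xi),\qquad \mathcal Sv=(2\pi)^{-d}\sum_{j,\xi}\tilde\chi_j\,e^{ix\cdot\xi}D_\xi^{-1}v_{j,\xi}.$$

The maps $\mathcal F:\mathcal E\to\mathcal H$ and $\mathcal S:\mathcal H\to\mathcal E$ are bounded uniformly in $n$, and $\mathcal S\mathcal F=\sum\chi_j$. By (3), $Lf$ depends only on $f$ near $\{\rho\ge\delta\}$. Setting $\mathcal L=\mathcal FL\mathcal S$, we obtain

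$$L\mathcal S\mathcal F=L,\qquad\mathcal L\mathcal F=\mathcal FL,\qquad\|\mathcal L\|_{\mathcal H}\le C. \tag{7}$$

The entries of $\mathcal L$ are

$$(2\pi)^{-d}D_\xi\,\widehat{\kappa_{jj'}}(0,\xi,-\eta)\,D_\eta^{-1},\qquad \kappa_{jj'}=\varphi_n(t)\chi_j(x)\tilde\chi_{j'}(y)U_{jj'}. \tag{8}$$

Given $\mu\ge1$, write $\mathcal H=\bigoplus_{k\ge0}\mathcal H_k$. The shell $\mathcal H_0$ has the indices with $q_j(\xi)<\mu$. For $k\geq1$, the shell $\mathcal H_k$ has those with $\mu\lambda^{k-1}\le q_j(\xi)<\mu\lambda^k$. Then $\dim\mathcal H_k\le C(\mu\lambda^k)^d$.

Let $\mathcal L_{kl}:\mathcal H_l\to\mathcal H_k$ be the blocks of $\mathcal L$. Write $\mathcal L=\mathcal L'+\mathcal L''$, where $\mathcal L'$ consists of the blocks with $k<l$. For positive weights $w_k$, let $\mathcal H[w]$ be the space with squared norm $\sum w_k^2\|v_k\|^2$.

**Lemma 3.** *The following hold with constants independent of $n$, $\mu$, $k$, $l$ and $w$.*

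*(i) If $w_k\le\epsilon w_{k+1}$ for all $k$, with $\epsilon\le\frac12$, then $\|\mathcal L'\|_{\mathcal H[w]}\le C\epsilon$.*

*(ii) For $k\ge\max(l,1)$,*

$$\|\mathcal L_{kl}\|\le C(\mu\lambda^k)^{d+1}\Big(\frac{C_1n^\sigma}{\mu\lambda^k}\Big)^n .$$

*Proof.* (i) Every block has norm at most $C$, by (7). So for each $p\ge1$, the operator with blocks $(\mathcal L_{k,k+p})_{k\geq 0}$ has norm at most $C\epsilon^p$ on $\mathcal H[w]$. Sum over $p$.

(ii) The indices of such a block satisfy $q_{j'}(\eta)<\mu\lambda^k\le\lambda q_j(\xi)$. Hence $(0,\xi,-\eta)$ lies in the cone (6), and $|\xi|$ is comparable to $\mu\lambda^k$. Apply (5) to (8), absorbing the factor $e^n$ into $C_1$. Then bound the operator norm by the Hilbert–Schmidt norm. ∎

## 4. The upper bound

*Proof of Theorem 1(a).* Take $\sigma=1$ and $[t_0,t_1]=[1,2]$. Fix $0\le\psi\in C_c^\infty((1,2))$ with $\int\psi=1$. Let $\varphi_n$ be the $n$-fold convolution power of $n\psi(nt)$. It is supported in $[1,2]$ and has integral one.

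For $\alpha'\le n$, placing $\alpha'$ derivatives on distinct factors gives

$$|\partial^{\alpha+\alpha'}\varphi_n|\le C_\alpha n^{\alpha+2}(Cn)^{\alpha'}.$$

Thus $e^{-n}\varphi_n$ is 1-regular.

Put $\epsilon=\lambda^{-n/3}$. We have $\hat\varphi_n(\omega)=\int\varphi_ne^{-i\omega t}dt=\hat\psi(\omega/n)^n$ and $\hat\psi(0)=1$. So there is $c>0$ with

$$|\hat\varphi_n(\omega)|\ge\epsilon^{1/4}\qquad(\omega\in\mathbb C,\ |\omega|\le cn). \tag{9}$$

Choose $\mu=2C_1n$ and $w_k=\epsilon^{-k}$. For large $n$, Lemma 3(ii) gives $\|\mathcal L_{kl}\|\le\epsilon^{2k}$ when $k\ge\max(l,1)$. Together with Lemma 3(i), this yields

$$\|\mathcal L-\mathcal L_{00}\|_{\mathcal H[w]}\le C\epsilon,\qquad\|\mathcal L_{00}\|\le C,\qquad r:=\dim\mathcal H_0\le Cn^d. \tag{10}$$

Let $\mathcal Q$ be a $\mathcal G$-invariant subspace of $\bigoplus_{|\omega|\le cn}\mathcal Q_\omega$ of finite dimension $D>r$. The eigenvalues of $L$ on $\mathcal Q$ are values $\hat\varphi_n(\omega)$, and are nonzero by (9). By (7), $\mathcal F$ is then injective on $\mathcal Q$ and conjugates $L|_{\mathcal Q}$ to $\mathcal L|_{\mathcal F\mathcal Q}$.

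Fourier coefficients of smooth functions decay rapidly, so $\mathcal F\mathcal Q\subset\mathcal H[w]$. By (10), in this norm all singular values of $\mathcal L|_{\mathcal F\mathcal Q}$ are at most $C$, and all but $r$ of them are at most $C\epsilon$. Hence

$$\epsilon^{D/4}\le\big|\det\mathcal L|_{\mathcal F\mathcal Q}\big|\le C^D\epsilon^{D-r}.$$

For large $n$ we have $C\le\epsilon^{-1/4}$, and it follows that $D\le2r$.

Every finite set of generalized eigenvectors lies in a finite-dimensional invariant subspace. Thus $\mathcal N(cn)\le2r\le Cn^d$ for all large $n$. ∎

The same estimate bounds angular momentum by frequency. We will need this in §8.

**Proposition 4.** *Let $Y$ be an analytic vector field on $X$. There is $C$ such that, if $0\ne f\in\mathcal E^\infty$ satisfies $\mathcal Gf=-i\omega f$ and $Yf=imf$, then $|m|\le C(1+|\omega|)$.*

*Proof.* Choose a sufficiently large $n=3p\le C(1+|\omega|)$ with $|\omega|\le cn$. The vector $v=\mathcal Ff$ satisfies $\mathcal Lv=\hat\varphi_n(\omega)v$. By (9) and (10),

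$$\|v\|_{\mathcal H[w]}\le C\epsilon^{-1/4}\|f\|_{\mathcal E}.$$

On the $k$-th shell, $w_k=\lambda^{pk}$ and $|\xi|\le Cp\lambda^k$. Therefore

$$\|\partial^\alpha(\chi_jf)\|_{\mathcal E}\le C^pp^{|\alpha|}\|f\|_{\mathcal E}\qquad(|\alpha|\le p).$$

In a chart, Taylor's formula gives $Y^p=\sum_{|\alpha|\le p}c_\alpha\partial^\alpha$, with

$$c_\alpha(x)=\frac1{\alpha!}\,\partial_s^p(e^{sY}x-x)^\alpha\big|_{s=0}.$$

Cauchy's estimates give $\|c_\alpha\|_{C^1}\le C^pp!/\alpha!\le (C')^pp^{p-|\alpha|}$. Summing over $\alpha$ and $j$, we get

$$|m|^p\|f\|_{\mathcal E(K^\circ)}\le(Cp)^p\|f\|_{\mathcal E},$$

where the norm on the left is the $H^1\oplus L^2$ norm on $K^\circ$.

Finally, $\epsilon^{1/4}\|f\|_{\mathcal E}\le\|Lf\|_{\mathcal E}\le C\|f\|_{\mathcal E(K^\circ)}$, by (9) and (3). Thus $|m|\le Cp$. ∎

## 5. The Poisson formula

*Proof of Theorem 1(b).* Let $\varphi$ be smooth and supported in $[t_0,t_1]\subset(0,\infty)$. Integration by parts gives

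$$|\hat\varphi(\omega)|\le C\|\varphi\|_{C^{d+1}}(1+|\omega|)^{-d-1}\qquad(\operatorname{Im}\omega\le C). \tag{11}$$

By (a), $\sum e^{-i\omega t}$ therefore converges in $\mathcal D'((0,\infty))$. By density, it suffices to prove $\langle\Theta,\varphi\rangle=\sum\hat\varphi(\omega)$ for $\varphi$ of Gevrey class 2.

Apply §3 with $\sigma=2$, $\mu=1$ and $\varphi_n=\varphi$. Now $\mathcal L$ does not depend on $n$. Taking $n$ to be about a small constant times $\lambda^{k/2}$ in Lemma 3(ii) gives

$$\|\mathcal L_{kl}\|\le C\exp(-c\lambda^{k/2})\qquad(k\ge l). \tag{12}$$

*Step 1: $\mathcal L$ is trace class on $\mathcal H_*=\mathcal H[e^{k^3}]$.* The trace norm of the $(k,l)$ block on this space is at most $C\lambda^{dk}e^{k^3-l^3}\|\mathcal L_{kl}\|$. The sum over $k<l$ converges, because there $l^3-k^3\ge l^2$. The sum over $k\ge l$ converges by (12).

*Step 2: its trace is $\langle\Theta,\varphi\rangle$.* By (8),

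$$\operatorname{Tr}\mathcal L=\sum_j(2\pi)^{-d}\sum_{\xi\in\mathbb Z^d}\operatorname{tr}\widehat{\kappa_{jj}}(0,\xi,-\xi),$$

and the series converges absolutely. For smooth $\kappa$ with compact support in $\mathbb R\times(-\pi,\pi)^{2d}$, Fourier inversion gives

$$(2\pi)^{-d}\sum_\xi\hat\kappa(0,\xi,-\xi)=\iint\kappa(t,x,x)\,dx\,dt.$$

Apply this to the convolution of $\operatorname{tr}\kappa_{jj}$ with an approximate identity. The left side converges by dominated convergence. The right side converges by continuity of restriction under the wave front condition verified in §2 [Hö1, Theorems 8.2.3–8.2.4]. Since $\sum\chi_j\tilde\chi_j=1$ near $\{\rho\ge\rho_0\}$, the result is $\langle\Theta,\varphi\rangle$.

*Step 3: its nonzero eigenvalues.* Let $\mathfrak s\supset\mathcal H_*$ be the space of rapidly decreasing sequences, and fix $\zeta\ne0$. We claim that every generalized $\zeta$-eigenvector of $\mathcal L$ in $\mathfrak s$ lies in $\mathcal H_*$.

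By Lemma 3(i), for large $s$ the operator $\zeta-\mathcal L'$ is invertible on both $\mathcal H[e^{sk}]$ and $\mathcal H_{**}:=\mathcal H[e^{k^3+sk}]$. By (12), $\mathcal L''$ maps $\mathcal H$ into $\mathcal H_{**}$. Suppose $v\in\mathfrak s$ and $(\zeta-\mathcal L)v\in\mathcal H_{**}$. Then $(\zeta-\mathcal L')v\in\mathcal H_{**}$, and injectivity on $\mathcal H[e^{sk}]$ gives $v\in\mathcal H_{**}$. Induction along a Jordan chain proves the claim.

Next, $\mathcal F$ maps $\mathcal E^\infty$ to $\mathfrak s$, and $L\mathcal S$ maps $\mathfrak s$ to $\mathcal E^\infty$. Their two products are $\mathcal L$ and $L$. So the generalized $\zeta$-eigenspace $E_\zeta$ of $L$ in $\mathcal E^\infty$ is isomorphic to that of $\mathcal L$ in $\mathfrak s$. By the claim, the latter is the generalized eigenspace in $\mathcal H_*$. In particular, $E_\zeta$ is finite-dimensional.

Since $\mathcal G$ commutes with $L$, it preserves $E_\zeta$. Its Jordan decomposition there gives

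$$E_\zeta=\bigoplus_{\hat\varphi(\omega)=\zeta}\mathcal Q_\omega .$$

Lidskii's theorem now yields

$$\langle\Theta,\varphi\rangle=\operatorname{Tr}\mathcal L=\sum_{\zeta\neq0}\zeta\dim E_\zeta=\sum_\omega\hat\varphi(\omega).\qquad∎$$

## 6. Singularities at the periods

*Proof of the formula in Theorem 1(c).* We reduce to the computation of Duistermaat and Guillemin. In this section, $\equiv$ denotes equality modulo smooth kernels or smooth functions.

On $\tilde X$ write $N^2P=\partial_t^2+P_1\partial_t+P_2$. The two characteristic roots $H(z)$ and $-H(-z)$ are distinct. Solving order by order therefore gives a classical operator $A\in\Psi^1(\tilde X)$, with principal symbol $H$, such that $A^2+iP_1A\equiv P_2$.

Let $\bar A$ be the complex conjugate operator. Let $S(f_+,f_-)$ be the Cauchy data at $t=0$ of $e^{-itA}f_++e^{it\bar A}f_-$. Since the roots are distinct, $S$ has a parametrix $S^{-1}$. Well-posedness of the Cauchy problem gives

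$$\tilde U(t)\equiv S\operatorname{diag}(e^{-itA},e^{it\bar A})S^{-1}.$$

The diagonal entries are Fourier integral operators associated with $\Phi^t$ and $z\mapsto-\Phi^t(-z)$.

For each $\gamma$, choose $B_\gamma\in\Psi^0$ microlocally equal to the identity near $\gamma$ and microsupported in a small conic neighbourhood of it. Put $B=\sum B_\gamma$.

The distribution $\Theta$ is the flat trace of $\chi\tilde U(t)$, where $\chi\in C_c^\infty(X^\circ)$ equals one near $\{\rho\ge\rho_0\}$. Replace $\chi$ by $S\operatorname{diag}(B,\bar B)S^{-1}$. For $t$ near $T$, the wave front relation of the difference has no fixed points, so the flat trace changes by a smooth function. Since $H\ne0$ on the microsupport of $B$, time averages of the new operator are smoothing. Cyclicity of the trace gives

$$\Theta(t)\equiv2\operatorname{Re}\sum_\gamma\operatorname{Tr}(B_\gamma e^{-itA})\qquad\text{near }T. \tag{13}$$

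We next remove the subprincipal symbol of $A$. Identify functions with half-densities using the metric volume. Then $P$ has zero subprincipal symbol. Microlocally near $\tau=-H$ we have $P\equiv Q(D_t+A)$, where the principal symbol of $Q$ restricts to $e=2|\xi|_h/N>0$ on $\tau=-H$. The product formula for subprincipal symbols gives

$$\operatorname{sub}A=\tfrac1{2i}\{H,\log e\}.$$

Conjugating $A$ and $B_\gamma$ by an elliptic operator with principal symbol $e^{1/2}$ makes $\operatorname{sub}A=0$ and preserves (13).

Near $\gamma$, the operator $(\operatorname{sgn}H)A$ now agrees, modulo order $-1$, with a positive elliptic self-adjoint operator $A_\gamma\in\Psi^1(\tilde X)$ of zero subprincipal symbol. The groups generated by these two operators have the same canonical relation and the same principal symbol near $\gamma$.

The computation in [DG, Theorem 4.5] is microlocal along each closed orbit. Modulo $L^1_{\rm loc}$, it gives

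$$\operatorname{Tr}(B_\gamma e^{-itA_\gamma})=\frac{i^{-m_\gamma}T_\gamma^\#}{2\pi i\,|\det(I-P_\gamma)|^{1/2}}\,(t-T-i0)^{-1}.$$

If $H>0$ on $\gamma$, this is the corresponding term in (13). If $H<0$, that term is its complex conjugate, which has the same real part. ∎

## 7. Small times and the lower bound

*Proof of Theorem 1(d).* Killing's equation gives $\nabla_ZZ=\frac12\nabla V$. If $V$ and $dV$ both vanished at $x$, then $t\mapsto(t,x)$ would be a complete null geodesic orthogonal to $Z$. This contradicts (R), so zero is a regular value of $V$. Also $V<0$ on $\partial X$, by (O).

Let $\Gamma(p,p')=-g(\exp_{p'}^{-1}p,\exp_{p'}^{-1}p)$. The Hadamard expansion [BGP, §§2.4–2.5] states that near the diagonal, for $t>t'$ and $k_0$ large,

$$G=\sum_{k=0}^{k_0}u_k\,\chi_+^{k-\frac{d-1}2}(\Gamma)+G_1 .$$

Here $G_1$ is $C^1$ across the diagonal, the $u_k$ are smooth, and $u_0=\frac12\pi^{(1-d)/2}$ on the diagonal.

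Take $p=(t,x)$ and $p'=(0,x)$. Taylor's formula and $g(Z,\nu)=-N$ give

$$\Gamma=t^2V_t(x),\qquad(\nu_p-\nu_{p'})\Gamma=4tN_t(x).$$

The functions $V_t$ and $N_t$ are smooth in $(t,x)$, with $V_0=V$ and $N_0=N$.

For small $t$, zero is a regular value of $V_t$ and $V_t<0$ on $\partial X$. So $\int\chi_+^a(V_t)\,b(t,x)\,dS$ is smooth up to $t=0$, for every $a$ and every smooth $b$. We also have

$$(\chi_+^a)'=\chi_+^{a-1},\qquad\chi_+^a(t^2V_t)=t^{2a}\chi_+^a(V_t).$$

Insert the expansion into (1). The term with $k=0$ in which the derivative falls on $\Gamma$ equals $\mathcal At^{-d}+O(t^{1-d})$. All other terms are $O(t^{1-d})$. Since $k_0$ can be taken large enough to make $G_1$ as regular as we wish, $\Theta$ is smooth for small $t>0$.

For the remaining assertions we may replace each $\omega$ by $\omega-iC$, and $\Theta$ by $e^{-Ct}\Theta$. By (a), this changes the sum in (2) by $O(1)$. So assume $\operatorname{Im}\omega\le-1$.

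Choose $\varphi\in C_c^\infty((1,2))$ with $\int\varphi\,t^{-d}dt=1$. Testing (b) against $s\varphi(st)$ gives

$$\sum_\omega\hat\varphi(\omega/s)=\mathcal As^d+O(s^{d-1})\qquad(s\ge1). \tag{14}$$

By (11) and (a), for any $b\ge1$ the left side has modulus at most

$$C\mathcal N(bs)+C\sum_{|\omega|>bs}(s/|\omega|)^{d+1}\le C\mathcal N(bs)+Cs^d/b .$$

If $\mathcal A\ne0$, a large fixed $b$ gives $\mathcal N(bs)\ge cs^d$ for large $s$.

To obtain (2), integrate (14) against $s^{-d-1}ds$ over $[1,R]$, and use

$$\int_0^\infty\hat\varphi(\omega/s)s^{-d-1}ds=(d-1)!\,(i\omega)^{-d}.$$

For $|\omega|\le R$, replacing $[1,R]$ by $(0,\infty)$ causes an error $O(|\omega|^{-d-1}+R^{-d})$. Each term with $|\omega|>R$ is $O(R|\omega|^{-d-1})$. By (a), these errors sum to $O(1)$. ∎

## 8. Kerr–de Sitter

### 8.1 The metric and condition (O)

Let $\Lambda,\mathfrak m>0$ and $a\in\mathbb R$. In this section put

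$$\alpha=\Lambda a^2/3,\quad\Xi=1+\alpha,\quad s=\sin^2\theta,\quad\Delta_\theta=\Xi-\alpha s,\quad\varrho^2=r^2+a^2\cos^2\theta,$$

$$\Delta(r)=(r^2+a^2)(1-\Lambda r^2/3)-2\mathfrak mr .$$

*Subextremal* means that $\Delta$ has four distinct real roots. The two largest, $0<r_-<r_+$, are the event and cosmological horizons.

Let $f$ be an odd power of the affine function of $r$ that equals $\pm1$ at $r_\pm$. Starting from Boyer–Lindquist coordinates, define

$$t=t_{BL}-\int\frac{\Xi f\,(r^2+a^2)}\Delta\,dr,\qquad\phi=\phi_{BL}-\int\frac{\Xi fa}\Delta\,dr.$$

On the covector $-E\,dt+J\,d\phi+\xi\,dr+\eta\,d\theta$, the dual metric is

$$\varrho^2g^{-1}=\Delta\xi^2+2f\mathcal P\xi-\frac{1-f^2}\Delta\mathcal P^2+\mathcal K, \tag{15}$$

$$\mathcal P=\Xi\big((r^2+a^2)E-aJ\big),\qquad\mathcal K=\Delta_\theta\eta^2+\frac{\Xi^2(J-aEs)^2}{\Delta_\theta s}.$$

It is analytic across the horizons and the axis.

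The covector $dt$ is timelike wherever $(1-f^2)/\Delta>a^2/(r^2+a^2)^2$. As the odd power grows, the left side increases to $1/\Delta>1/(r^2+a^2)$ on $(r_-,r_+)$, and to $+\infty$ at $r_\pm$. By compactness, a large power gives the inequality on $[r_-,r_+]$. It then holds on $I=[r_--\varepsilon,r_++\varepsilon]$ for small $\varepsilon>0$. Put $X=I\times S^2$.

At the boundary $\Delta<0$, so $dr$ is timelike. Its sign on future-directed causal vectors is that of

$$-g^{-1}(dt,dr)=\Xi f(r^2+a^2)/\varrho^2.$$

This proves (O). Using the angle $\phi-\Omega t$ puts $Z=\partial_t+\Omega\partial_\phi$ in the form of §1.2. The density $N\,dS$ is independent of $\Omega$, and

$$\Xi^2\varrho^2V=\Delta(1-a\Omega s)^2-\Delta_\theta s\,\big(\Omega(r^2+a^2)-a\big)^2. \tag{16}$$

### 8.2 The allowed values of $\Omega$

If $a\Omega=1$, then $V<0$ on the equator. Otherwise put $b=\Omega/(1-a\Omega)$. On the equator, $-V$ is a positive multiple of

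$$p_b(r)=(br^2-a)^2-\Delta=(b^2+\Lambda/3)r^4-(1-\alpha+2ab)r^2+2\mathfrak mr .$$

Thus $Z$ is timelike somewhere on the equator exactly when $b_-<b<b_+$, where

$$b_-=\min_{[r_-,r_+]}\frac{a-\sqrt\Delta}{r^2},\qquad b_+=\max_{[r_-,r_+]}\frac{a+\sqrt\Delta}{r^2}.$$

Both extrema are attained only in the interior, because $\sqrt\Delta$ has infinite slope at $r_\pm$. The choices $\Omega=a/(r_0^2+a^2)$ with $r_0\in[r_-,r_+]$, made in [PV1, PV2], correspond to $b=a/r_0^2\in(b_-,b_+)$.

For $b\in[b_-,b_+]$, the polynomial $p_b$ is nonpositive at some $r>0$. This forces

$$1-\alpha+2ab>0. \tag{17}$$

In particular $1+ab>0$. So $\Omega=b/(1+ab)$ maps $[b_-,b_+]$ onto an interval $[\Omega_-,\Omega_+]$, on which $1-a\Omega>0$.

For $\Omega$ in this closed interval define

$$w(s)=(1-a\Omega)^2\frac{s\,\Delta_\theta}{(1-a\Omega s)^2},\qquad\text{so that } w(0)=0,\ \ w(1)=1 .$$

The derivative $w'$ has the sign of $\Xi+(a\Omega\Xi-2\alpha)s$. This affine function is positive at $s=0$, and equals $(1-a\Omega)(1-\alpha+2ab)$ at $s=1$. By (17), $w'>0$ on $[0,1]$.

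### 8.3 Condition (R)

Let $\Omega\in(\Omega_-,\Omega_+)$, and take a null geodesic orthogonal to $Z$. Then $E=\Omega J$. With $\ell=\Xi(1-a\Omega)J$ we have

$$\mathcal P=\ell(br^2-a),\qquad\mathcal K=\Delta_\theta\eta^2+\ell^2/w(s)\ge\ell^2 .$$

Parametrize the geodesic by the Hamiltonian flow of one half of (15). This parameter is comparable to the affine one. The quantities $\ell$ and $\mathcal K$ are conserved, and Hamilton's equations give

$$\dot r^2=\mathcal R(r),\qquad\ddot r=\tfrac12\mathcal R'(r),\qquad \mathcal R=\mathcal P^2-\mathcal K\Delta=\ell^2p_b+(\mathcal K-\ell^2)(-\Delta).$$

*The case $\mathcal K>0$.* Choose $r_1\in(r_-,r_+)$ with $p_b(r_1)<0$. Both $p_b$ and $-\Delta$ are quartics with positive leading coefficient and odd part $2\mathfrak mr$. Both are negative at $r_1$, hence also at $-r_1$. Both are positive at the endpoints of $I$.

Therefore $\mathcal R$ has signs $+,-,+,-,+$ at $-\infty,\ -r_1,\ r_--\varepsilon,\ r_1,\ r_++\varepsilon$. Its four roots are thus simple. The set $I\cap\{\mathcal R\ge0\}$ consists of two intervals, each joining an endpoint of $I$ to a simple root. The radial motion has at most one turning point, and stays in $I$ only for a bounded parameter interval. So the geodesic is past incomplete in $M$.

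*The case $\mathcal K=0$.* Then $J=E=0$, and the momentum is $\xi\,dr$ with $r=r_\pm$. Since the geodesic is future-directed, $\dot t=-\Xi f(r^2+a^2)\xi>0$. So $\xi$ has the sign of $\Delta'(r_\pm)$. The equation $\dot\xi=-\frac12\Delta'(r_\pm)\xi^2$ then blows up at a finite parameter value in the past.

This proves (R), and with it the upper bound in Theorem 2.

### 8.4 The lower bound

The coefficient $\mathcal A(\Omega)=\frac2\pi\int\delta'(V)N\,dS$ may vanish for the given $\Omega$. We first find another allowed value where it does not.

**Lemma 5.** *$|\mathcal A(\Omega)|\to\infty$ as $\Omega\uparrow\Omega_+$.*

*Proof.* By (16), $-V$ is a positive smooth multiple of $F=w(s)(br^2-a)^2-\Delta$. We determine the critical zeros of $F$ for $b=b_+$.

At a zero where $w(s)(br^2-a)=0$, we have $\Delta=0$ and $\partial_rF=-\Delta'\neq0$. At any other zero, $\partial_\theta F=0$ forces $s=1$, because $w'>0$.

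On the equator, $F=p_{b_+}$ is nonnegative on $I$ and vanishes at some $r_*\in(r_-,r_+)$. Since $p_{b_+}(0)=0$ and $p_{b_+}'(0)>0$, this quartic has a root at zero and a negative root. So $r_*$ is its only positive root, and it is exactly double.

Hence $(r_*,0)$ is the only critical zero in the variables $(r,\cos\theta)$. The Hessian of $F$ there is diagonal, with entries

$$p_{b_+}''(r_*)>0,\qquad-2w'(1)\Delta(r_*)<0.$$

By the Morse lemma with parameters, there are local coordinates $(x,y)$, depending smoothly on $\Omega$, in which $V=xy+e(\Omega)$ with $e(\Omega_+)=0$. For $\Omega<\Omega_+$ close to $\Omega_+$, we have $e\neq0$, because zero is then a regular value of $V$.

Split the integral defining $\mathcal A$ using a cutoff equal to one near the critical point. The part away from that point stays bounded as $\Omega\uparrow\Omega_+$. After integration in $\phi$, the remaining part is $\iint\delta'(xy+e)\psi\,dx\,dy$. Here $\psi$ is a test function depending smoothly on $\Omega$, and $\psi(0,0)$ is bounded below by a positive constant.

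For fixed $\psi$, differentiate $\iint\delta(xy+e)\psi=\int\psi(x,-e/x)\,dx/|x|$ in $e$ and substitute $y=-e/x$. This gives

$$\iint\delta'(xy+e)\psi\,dx\,dy=\frac1e\int\operatorname{sgn}(y)\,(\partial_y\psi)(-e/y,y)\,dy=\frac{-2\psi(0,0)+o(1)}e,$$

where the last step uses dominated convergence. ∎

*End of the proof of Theorem 2.* Choose $\Omega'\in(\Omega_-,\Omega_+)$ with $\mathcal A(\Omega')\neq0$. By Theorem 1(d), its counting function satisfies $\mathcal N_{\Omega'}(R)\ge cR^3$ for large $R$.

Each space $\mathcal Q_{\omega'}$ for $\Omega'$ is finite-dimensional and invariant under rotation about the axis. It therefore splits into subspaces on which $\partial_\phi=im$. Every nonzero such subspace contains a true eigenvector of the generator. By Proposition 4, $|m|\le C(1+|\omega'|)$.

With respect to any other allowed $\Omega$, the same subspace consists of generalized modes of frequency

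$$\omega=\omega'-(\Omega-\Omega')m .$$

Thus $\mathcal N_\Omega(C'R)\ge\mathcal N_{\Omega'}(R)\ge cR^3$ for large $R$. ∎
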